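# The compressible Euler and acoustic limits of the Boltzmann equation with an arbitrary Maxwell wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the compressible Euler limit for the hard-sphere Boltzmann equation in a three-dimensional half-space with Maxwell reflection, uniformly in the accommodation coefficient $\alpha\in[0,1]$. The Euler flow is any small analytic solution, its amplitude is independent of the Knudsen number $\varepsilon$, and the kinetic data are well prepared. The flow need not match the velocity or temperature of the wall, so boundary layers appear at leading order. The rate is $\varepsilon^{1/4}$, and it is sharp. We deduce the acoustic limit for every fluctuation size $\delta_\varepsilon\to0$. For $\alpha$ of order one this was known for $\delta_\varepsilon=O(\sqrt\varepsilon)$.

## 1. Introduction

Write $x=(x',y)\in\Omega=\mathbb R^2\times(0,\infty)$, $v=(v',v_3)$, $Rv=(v',-v_3)$ and $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. Let $Q$ be the symmetrized hard-sphere collision operator. We study
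$$
\begin{aligned}
&\partial_tF+v\cdot\nabla_xF=\varepsilon^{-1}Q(F,F),\\
&F(v)=(1-\alpha)F(Rv)+\alpha\sqrt{2\pi}\,\mu(v)\int_{w_3<0}|w_3|F(w)\,dw\qquad(y=0,\ v_3>0).
\end{aligned}\tag{1.1}
$$
For $W=(p,u,\theta)\in\mathbb R^5$, let $\mathcal M_W$ be the Maxwellian with pressure $1+p$, velocity $u$ and temperature $1+\theta$. Put
$$
m(W)=\frac{\mathcal M_W-\mu}{\sqrt\mu}=W\cdot e+n(W),\qquad W\cdot e=\Big(p+u\cdot v+\theta\,\frac{|v|^2-5}2\Big)\sqrt\mu ,
$$
so that $n(W)=O(|W|^2)$. With $D_t=\partial_t+u\cdot\nabla$, the Euler system is
$$
D_tp+\tfrac53(1+p)\operatorname{div}u=0,\quad D_tu+\tfrac{1+\theta}{1+p}\nabla p=0,\quad D_t\theta+\tfrac23(1+\theta)\operatorname{div}u=0,\quad u_3|_{y=0}=0.\tag{1.2}
$$
Its linearization at $W=0$ is the acoustic system.

### Previous results

Without boundaries, the Euler limit is due to Nishida [N1] for small analytic data and to Caflisch [C] for smooth flows. Guo, Jang and Jiang [GJJ] obtained the acoustic limit in optimal scaling.

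In the half-space, the Euler limit is known when there is no leading-order layer. Guo, Huang and Wang [GHW] treated $\alpha=0$, together with the acoustic limit. Jiang, Luo and Tang treated $\alpha=O(\sqrt\varepsilon)$ in [JLT1]. In [JLT2] they treated $\alpha=1$, under a matching condition between the wall and the Euler flow.

For $\alpha$ of order one and no matching, the best compressible results I know concern the linear acoustic system, with $F-\mu$ of size $\delta$:

* Jiang, Levermore and Masmoudi [JLM] treat renormalized solutions in bounded domains with $\delta=O(\sqrt\varepsilon)$.
* Jiang and Wu [JW] justify a Hilbert expansion for (1.1), with $\delta=\sqrt\varepsilon$, fixed $\alpha\in(0,1]$ and well-prepared Sobolev data. Their rate is $\varepsilon^{1/4}$. They pose the compressible Euler limit with $\alpha$ of order one as an open problem.

In the *incompressible* scaling, Euler limits with such walls have been obtained in analytic spaces [JK, KN, JWWZ]. For the inviscid limit of Navier–Stokes equations with analytic data, see [SC, WWZ].

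### New results

Fix $l\ge3$. We write $\|\cdot\|$ for the $L^2$ norm. We set $\|f\|_\infty=\operatorname{ess\,sup}\langle v\rangle^l|f|$, omitting the weight for functions that do not depend on $v$. Solutions are mild: they satisfy the equation along almost every characteristic.

**Theorem 1 (Euler limit).** *There are constants $\delta_0,\varepsilon_0,T,c,C>0$, depending only on $l$, with the following property. Let $0<\delta\le\delta_0$, and let $W^E=(p^E,u^E,\theta^E)$ be a solution of (1.2) with*
$$
\sup_{|t|\le1}\|\partial_{t,x}^\beta W^E(t)\|\le\delta\,|\beta|!\qquad(\beta\in\mathbb N^4).\tag{1.3}
$$
*For every $\varepsilon\in(0,\varepsilon_0]$ and $\alpha\in[0,1]$ there is a datum $\mu+\sqrt\mu f^{\rm in}\ge0$ such that the following holds. If $\mu+\sqrt\mu f_0\ge0$ and*
$$\|f_0-f^{\rm in}\|+\|f_0-f^{\rm in}\|_\infty\le\delta e^{-c/\varepsilon},$$
*then (1.1) has a solution $F=\mu+\sqrt\mu f\ge0$ on $[0,T]$ with $f(0)=f_0$. It is unique in the class $\|f\|_\infty\le C\delta_0$. For $t\in[0,T]$:*

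*(a) $\|f(t)\|_\infty\le C\delta$ and $\|f(t)-m(W^E(t))\|\le C\delta\varepsilon^{1/4}$.*

*(b) $\|(f-m(W^E))(t,x,\cdot)\|_{L^2_v}\le C\delta\varepsilon^{1/4}\min(y,1)^{-1/2}$ for almost every $x$.*

*(c) If $\alpha=\alpha_\varepsilon$ satisfies $\alpha_\varepsilon/\sqrt\varepsilon\to\infty$, and $(u^E,\theta^E)(t)$ is not identically zero on the wall, then*
$$\liminf_{\varepsilon\to0}\varepsilon^{-1/4}\|f(t)-m(W^E(t))\|>0 .$$

Section 8 shows that every small, sufficiently analytic, reflection-symmetric datum generates a solution satisfying (1.3). A small Gaussian temperature bump centred on the wall is an example, and (c) applies to it for small $t$.

We extend fluid states to $\mathbb R^3$ by reflection: $u_3$ is odd in $y$, and the other components are even.

**Theorem 2 (acoustic limit in optimal scaling).** *Let $\tau>0$, and let $V$ solve the acoustic system with datum $V_0\in L^2(\Omega)$. Let $0<\delta_\varepsilon\to0$ and $\alpha_\varepsilon\in[0,1]$ be arbitrary. For small $\varepsilon$ there are solutions $F_\varepsilon=\mu+\delta_\varepsilon\sqrt\mu f_\varepsilon\ge0$ of (1.1) on $[0,\tau]$ with*
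$$\sup_{0\le t\le\tau}\|f_\varepsilon-V\cdot e\|\to0 .$$
*There is a constant $C_*=C_*(l)$ such that, if $e^{C_*(1+\tau)|D|}V_0\in L^2(\mathbb R^3)$, this supremum is $O(\varepsilon^{1/4}+\delta_\varepsilon)$ and $\|f_\varepsilon\|_\infty=O(1)$, uniformly in $\alpha_\varepsilon$.*

Thus the amplitude $\sqrt\varepsilon$ of [JW] is raised to order one, the limit may be nonlinear, and the estimates are uniform in $\alpha$. As in [JW], the kinetic data are well prepared. Our rates require analyticity and our admissible perturbations are exponentially small. We do not recover the higher-order expansion of [JW] for Sobolev data.

### Method

We do not use a Hilbert expansion. The nonlinear terms lose derivatives, including a time derivative, so we look for a solution that is analytic in time. Prescribing its initial value would require compatibility conditions of all orders. Instead we expand it in exponentials $e^{\lambda t}$. Such expansions are not unique, and we use this freedom to move $\lambda$ away from the spectrum of the linearized problem. The resolvent then gains a full derivative, and a contraction argument applies.

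The rewriting of exponentials is an interpolation formula in the style of Leont'ev [L]. We also use a corrector in the spirit of Kato [K], a variant of the macro–micro decomposition [LYY], and the $L^2$–$L^\infty$ idea of Guo [G]. Analyticity in time appears in [KN], and conservation laws are combined with Hardy's inequality in [JWWZ].

## 2. Preliminaries

Constants never depend on $\varepsilon\in(0,1]$, $\alpha$ or $\delta$. Put
$$\mathcal D=\partial_t+v\cdot\nabla_x,\qquad \Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g),\qquad L=-2\Gamma(\sqrt\mu,\cdot)=\nu-K .$$
Let $\Gamma^+$ be the gain part of $\Gamma$. Let $P$ be the orthogonal projection onto $\ker L$, and write $h^\perp=(I-P)h$ and $\|h\|_\nu=\|\nu^{1/2}h\|$.

We use the following standard facts [Gl, G].

* We have $\nu\simeq\langle v\rangle$. The operator $L$ is self-adjoint and commutes with $h\mapsto Rh:=h\circ R$. Moreover $\langle Lh,h\rangle\gtrsim\|h^\perp\|_\nu^2$.
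* The operators $K$ and $K_+=2\Gamma^+(\sqrt\mu,\cdot)$ are bounded for $\|\cdot\|$ and for $\|\cdot\|_\infty$. Also $\sup_v|Kh(v)|\lesssim\|h\|_{L^2_v}$.
* We have $P\Gamma=0$, and both $\Gamma$ and $\Gamma^+$ satisfy
$$
\|\nu^{-1}\Gamma(f,g)\|_\infty\lesssim\|f\|_\infty\|g\|_\infty,\qquad \|\nu^{-1/2}\Gamma(f,g)\|\lesssim\|f\|_\infty\|g\|_\nu .\tag{2.1}
$$

An orthonormal basis of $\ker L$ is
$$\chi_0=|v|^2\sqrt{\mu/15},\qquad \chi_j=v_j\sqrt\mu\quad(j=1,2,3),\qquad\chi_4=(|v|^2-5)\sqrt{\mu/10}.$$
The number $\langle v_j\chi_a,\chi_b\rangle$ equals $c_s=\sqrt{5/3}$ if $\{a,b\}=\{0,j\}$, and is zero otherwise.

**Flux moments.** The five components of $v_3e$ are linearly independent. We can therefore choose a vector $\psi$ of polynomials times $\sqrt\mu$ such that
$$\Lambda h:=\langle v_3h,\psi\rangle\quad\text{satisfies}\quad\Lambda(W\cdot e)=W .$$
We may take the $u_3$-component to be $\Lambda_3h=\langle v_3h,\sqrt\mu\rangle$. The subscript $*$ denotes the components $(u,\theta)$. In particular $\Lambda_*\sqrt\mu=0$.

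**The wall.** For $v_3>0$ put $h_{\rm in}(v)=h|_{y=0}(v)$ and $h_{\rm out}(v)=h|_{y=0}(Rv)$. Let $|\cdot|_\partial$ be the norm of $L^2(\{v_3>0\},v_3\,dv)$, and let $\Pi$ be the orthogonal projection onto $\sqrt\mu$ in that space. Then (1.1) reads
$$
\mathcal Df+\varepsilon^{-1}Lf=\varepsilon^{-1}\Gamma(f,f),\qquad Bf:=f_{\rm in}-(1-\alpha)f_{\rm out}-\alpha\Pi f_{\rm out}=0 .
$$
The condition $\Pi Bh=0$ is equivalent to $\Lambda_3h|_{y=0}=0$.

**Damped transport.** Let $\sigma=\sigma(v)$, with $\sigma_r=\operatorname{Re}\sigma$ bounded below by a positive constant. The problem $\mathcal Dh+\sigma h=S$, $Bh=b$, with datum at time $t_0$, is solved along characteristics, first for $v_3<0$ and then for $v_3>0$. The explicit formula and the energy identity on these two sets give
$$
\begin{aligned}
\|h\|_\infty&\lesssim\|h(t_0)\|_\infty+\|S/\sigma_r\|_\infty+\|b\|_\infty,\\
\sup_t\|h(t)\|+\|\sigma_r^{1/2}h\|_{L^2_{t,x,v}}&\lesssim\|h(t_0)\|+\|\sigma_r^{-1/2}S\|_{L^2_{t,x,v}}+\|v_3^{1/2}b\|_{L^2_{t,x',v}} .
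\end{aligned}\tag{2.2}
$$
The constants are independent of $\sigma$. For real $\sigma$ the solution operator preserves order. The same bounds, without the terms at fixed times, hold for the stationary problem $v_3\partial_yh+\sigma h=S$, $Bh=b$.

## 3. A resolvent estimate reaching into the left half-plane

In this section functions depend only on $(y,v)$. The parameter $\kappa\in(0,1)$ will be fixed in Section 5. Until then, implicit constants are independent of it. For $\omega\ge1$ define
$$
\|S\|_{Y_\omega}=\varepsilon^{-1/4}\big(\omega^{-1/2}\|PS\|+\varepsilon^{1/2}\|\nu^{-1/2}S^\perp\|\big)+\kappa\omega^{-1}\|PS\|_\infty+\varepsilon\|\nu^{-1}S^\perp\|_\infty,
$$
$$
\|h\|_{X_\omega}=\varepsilon^{-1/4}\big(\omega^{1/2}\|h\|_\nu+\varepsilon^{-1/2}\|h^\perp\|_\nu+\alpha^{1/2}|\Lambda_*h(0)|\big)+\|h\|_\infty+\|v_3\partial_yh\|_{Y_\omega},
$$
and $\|(S,b)\|_{Y_\omega}=\|S\|_{Y_\omega}+\varepsilon^{-1/4}\|b\|_\infty$.

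**Lemma 3.** *There is $\kappa_0>0$ such that the following holds for $\kappa\le\kappa_0$. Suppose that*
$$\varepsilon\omega\le\kappa,\qquad|\lambda|+|\xi|\le\omega\le200|\lambda|,\qquad\operatorname{Re}\lambda\ge-2|\operatorname{Im}\lambda|,\qquad|\lambda'|=|\lambda|,$$
*where $\xi\in\mathbb R^2$ and $\lambda,\lambda'\in\mathbb C$, and that*
$$|\arg(\lambda\lambda')|\le\pi-\tfrac14\quad\text{or}\quad|\xi|\ge2|\lambda|.\tag{3.1}$$
*For $(S,b)\in Y_\omega$ with $\Pi b=0$, the problem*
$$
(\lambda+i\xi\cdot v'+v_3\partial_y+\varepsilon^{-1}L)h+(\lambda'-\lambda)\langle h,\chi_0\rangle\chi_0=S,\qquad Bh=\sqrt\alpha\,b\tag{3.2}
$$
*has a unique solution in $X_\omega$, and $\|h\|_{X_\omega}\lesssim\|(S,b)\|_{Y_\omega}$.*

*Proof.* We first estimate a given solution. Put $q=\langle h,\chi_0\rangle$, $u_j=\langle h,\chi_j\rangle$ for $j=1,2,3$, and $h_\partial=(I-\Pi)h_{\rm out}$. Set
$$
\begin{aligned}
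E&=\omega^{1/2}\|h\|,& D^2&=\varepsilon^{-1}\|h^\perp\|_\nu^2+\alpha|h_\partial|_\partial^2,\\
A&=\omega^{1/2}(\|q\|+\|u_3\|+\|h^\perp\|_\nu),\quad& N&=\omega^{-1/2}\|PS\|+\varepsilon^{1/2}\|\nu^{-1/2}S^\perp\|+|b|_\partial .
\end{aligned}
$$

*Step 1: energy.* The boundary condition says that $h_{\rm in}=\Pi h_{\rm out}+(1-\alpha)h_\partial+\sqrt\alpha\,b$. By orthogonality and convexity,
$$|h_{\rm out}|_\partial^2-|h_{\rm in}|_\partial^2\ge\alpha|h_\partial|_\partial^2-|b|_\partial^2 .$$
Pairing (3.2) with $h$ and taking real parts gives
$$
\operatorname{Re}\lambda\,\|h\|^2+cD^2\le C\omega\|q\|^2+CN(E+D+N).\tag{3.3}
$$
Hence $D\lesssim E+N$. We also have $\omega^{1/2}\|h^\perp\|_\nu\le\kappa^{1/2}D$.

*Step 2: acoustic variables.* Let $J_j=\langle h^\perp,v_j\chi_0\rangle$, $\Sigma_{ij}=\langle h^\perp,v_i\chi_j\rangle$ and $\nabla=(i\xi,\partial_y)$. Taking moments of (3.2),
$$
\lambda'q+\nabla\cdot(c_su+J)=\langle S,\chi_0\rangle,\qquad \lambda u+c_s\nabla q+\nabla\cdot\Sigma=\langle S,v\sqrt\mu\rangle,\qquad u_3(0)=0 .
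$$
Each of $J_3,\Sigma_{13},\Sigma_{23}$ is a linear function of $P(v_3h)$. By (3.2), $\|\partial_yP(v_3h)\|\lesssim\omega\|h\|+\|PS\|$. The modulus $t_\partial$ of their traces therefore satisfies
$$t_\partial^2\lesssim\|h^\perp\|\,(\omega\|h\|+\|PS\|)\lesssim\kappa^{1/2}(E+N)^2 .$$

Extend $h$ by $h(-y,v)=h(y,Rv)$, and extend $S$ in the same way. Only these three traces produce Dirac masses in the moment equations. Take the Fourier transform in $y$ and put $k=(\xi,k_3)$. We obtain
$$\lambda'\hat q+ic_sk\cdot\hat u=s_0,\qquad\lambda\hat u+ic_sk\hat q=s,$$
where
$$\mathsf s:=|s_0|+|s|\lesssim\|\widehat{PS}\|_{L^2_v}+|k|\,\|\widehat{h^\perp}\|_{L^2_v}+t_\partial .$$
Thus $(\lambda\lambda'+c_s^2|k|^2)\hat q=\lambda s_0-ic_sk\cdot s$. By (3.1), $|\lambda\lambda'+c_s^2|k|^2|\gtrsim\omega^2+|k|^2$, so $(\omega+|k|)|\hat q|\lesssim\mathsf s$.

The second equation now gives $\omega|\hat u|\lesssim\mathsf s$, and then the first gives $|k_3\hat u_3|\lesssim\mathsf s$. So $|\hat q|+|\hat u_3|\lesssim\mathsf s/(\omega+|k|)$. Since $\|(\omega+|k|)^{-1}\|_{L^2(dk_3)}\lesssim\omega^{-1/2}$, Plancherel's theorem yields
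$$A\lesssim N+\kappa^{1/2}D+t_\partial\lesssim N+\kappa^{1/4}E .\tag{3.4}$$

*Step 3: reflection symmetry.* Pair (3.2) with $Rh$ and take imaginary parts. The collision term is real. The operator $Rv_3$ is skew-symmetric, so
$$
\Big|\operatorname{Im}\int_0^\infty\langle v_3\partial_yh,Rh\rangle\,dy\Big|=|\operatorname{Im}\langle h_{\rm in},h_{\rm out}\rangle_\partial|=\sqrt\alpha\,|\operatorname{Im}\langle b,h_\partial\rangle_\partial|\le ND .
$$
The part of $h$ that is odd in $v_3$ has norm at most $\|u_3\|+\|h^\perp\|$. Hence $\int\langle h,Rh\rangle\,dy=\|h\|^2+O(A^2/\omega)$.

By the values of $\langle v_j\chi_a,\chi_b\rangle$, every term of $\langle\xi\cdot v'h,Rh\rangle$ contains $q$ or $h^\perp$. Its integral is therefore $O(A(A+E))$. The term containing $\lambda'-\lambda$ is $O(A^2)$. Consequently
$$|\operatorname{Im}\lambda|\,\|h\|^2\lesssim A(A+E)+N(E+D).$$
Add four times this inequality to (3.3). Since $\operatorname{Re}\lambda+4|\operatorname{Im}\lambda|\gtrsim\omega$, we get
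$$E^2\lesssim A(A+E)+N(E+N).$$
By (3.4), $E+D\lesssim N$ if $\kappa_0$ is small.

We have $|\Lambda_*h(0)|\lesssim|h_\partial|_\partial+|b|_\partial$, and (3.2) expresses $v_3\partial_yh$ in terms of $h$ and $S$. It follows that the trace term and all the $L^2$ terms of $\|h\|_{X_\omega}$ are $O(\varepsilon^{-1/4}N)$.

*Step 4: supremum norm.* Let $M(v)=\sup_y|h(y,v)|$. Then
$$\int|v_3|M^2\,dv\le2\|h\|_\nu\|\nu^{-1/2}v_3\partial_yh\|\lesssim\varepsilon^{-1/2}N^2 .$$
Splitting at $|v_3|=a$ gives $\|M\|_{L^2_v}\lesssim a^{1/2}\|h\|_\infty+a^{-1/2}\varepsilon^{-1/4}N$. Splitting at $|v|=V$ gives
$$\|\nu^{-1}Kh\|_\infty\le CV^{-1}\|h\|_\infty+C_V\|M\|_{L^2_v}.$$
By (2.2) with $\sigma=\nu/\varepsilon$,
$$\|h\|_\infty\lesssim\|\nu^{-1}Kh\|_\infty+\kappa\|h\|_\infty+\varepsilon\|\nu^{-1}S\|_\infty+\|b\|_\infty .$$
Take $V$ large, then $a$ and $\kappa_0$ small. Since $\varepsilon\le\kappa/\omega$, we obtain $\|h\|_\infty\lesssim\|(S,b)\|_{Y_\omega}$. The remaining terms of $\|v_3\partial_yh\|_{Y_\omega}$ are bounded by using (3.2).

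*Step 5: existence.* Subtracting $\sqrt\alpha\,b\,1_{v_3>0}e^{-y}$ reduces the problem to $b=0$. We use the method of continuity on $X_\omega\cap\ker B$.

Within the hypotheses, $(\lambda,\lambda')$ can be deformed to $(\lambda,\bar\lambda)$ and then to $(|\lambda|,|\lambda|)$. At this last point, replace $L$ by $L_r=\nu-rK$ with $0\le r\le1$. We have $L_r\ge0$ and $\langle L_rh,h\rangle\ge\|h\|_\nu^2-C\|h\|^2$. The energy identity and the argument of Step 4 give a bound that is uniform in $r$, for fixed $\varepsilon$. At $r=0$ the problem is solved by (2.2). ∎

## 4. Exponential expansions

### 4.1. The conormal flow

Put $\varphi=1-e^{-y}$ and $Z=\varphi\partial_y$. The flow of $Z$ is
$$\Psi_z(y)=y+\log\big(1+(e^z-1)\varphi\big).$$
For real $z$ let $U_za=a\circ\Psi_z$. Direct computation gives
$$
U_z\partial_y=\mathsf a_z\partial_yU_z,\qquad U_z(1/\varphi)=\mathsf a_z/\varphi,\qquad\mathsf a_z=1+(e^{-z}-1)e^{-y}.\tag{4.1}
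$$
On each space $\mathsf B$ that we use, $\|U_z\|\le Ce^{2|z|}$. The group acts trivially on boundary values.

Fix a small $\vartheta>0$. Let $\mathcal O(\mathsf B)$ be the Banach space of those $a\in\mathsf B$ for which $z\mapsto U_za$ extends holomorphically to $|\operatorname{Im}z|<\vartheta$ and
$$\|a\|_{\mathsf B,\eta}:=\sup_{|s|<\vartheta}e^{\eta s}\|U_{is}a\|_{\mathsf B}<\infty .$$
Different $\eta\in\mathbb R$ give equivalent norms. The norm with index $\eta$ is adapted to functions with $Za\approx i\eta a$. Since $U_z$ is multiplicative, indices add under products.

We choose $\vartheta$, independently of $\kappa$, so small that the next lemma holds and
$$|\Psi_z-y|\le\varphi/2,\qquad|\mathsf a_z-1|\le1/2\qquad(|z|\le2\vartheta).\tag{4.2}$$

**Lemma 4.** *In Lemma 3, if $S\in\mathcal O(Y_\omega)$, then $h\in\mathcal O(X_\omega)$ and $\|h\|_{X_\omega,\eta}\lesssim\|(S,b)\|_{Y_\omega,\eta}$, uniformly in $\eta$.*

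*Proof.* In (3.2), replace $v_3\partial_y$ by $\mathsf a_zv_3\partial_y$ and $S$ by $U_zS$. The perturbation $(\mathsf a_z-1)v_3\partial_y:X_\omega\to Y_\omega$ has norm $O(|z|)$. For $|\operatorname{Re}z|,|\operatorname{Im}z|<\vartheta$, a Neumann series gives a unique solution $h_z$. It is holomorphic in $z$, and $\|h_z\|_{X_\omega}\lesssim\|(U_zS,b)\|_{Y_\omega}$.

For real $z$, uniqueness and (4.1) give $h_z=U_zh$. The group law extends this function to the whole strip. ∎

Define
$$\Delta_{\eta}a=\frac1{2\pi}\int_{\mathbb R}e^{-z^2-i\eta z}U_za\,dz .$$

**Lemma 5.** *For $a\in\mathcal O(\mathsf B)$ we have $a=\int\Delta_{\eta'}a\,d\eta'$. With $d=|\eta-\eta'|$,*
$$\|\Delta_{\eta'}a\|_{\eta'}+\|(Z-i\eta')\Delta_{\eta'}a\|_{\eta'}\lesssim e^{-\vartheta d}\|a\|_\eta .\tag{4.3}$$
*If also $Za\in\mathcal O(\mathsf B)$, then*
$$|\eta|\,\|\Delta_{\eta'}a\|_{\eta'}\lesssim(1+d)e^{-\vartheta d}\big(\|a\|_\eta+\|Za\|_\eta\big).\tag{4.4}$$

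*Proof.* Let $|s|,|s'|<\vartheta$. In the integral for $U_{is'}\Delta_{\eta'}a$, shift the contour by $i(s-s')$. This gives
$$e^{\eta's'}\|U_{is'}\Delta_{\eta'}a\|\lesssim e^{\eta's}\|U_{is}a\|\le e^{(\eta'-\eta)s}\|a\|_\eta .$$
Now optimize in $s$. Applying $Z-i\eta'$ replaces $e^{-z^2}$ by $2ze^{-z^2}$, so the same argument completes the proof of (4.3). Since $Z$ commutes with $\Delta_{\eta'}$ and $|\eta|\le|\eta'|+d$, (4.4) follows. The first assertion is Fourier inversion. ∎

### 4.2. Symbols

A *label* is a triple $(\lambda,\xi,\eta)\in\mathbb Z[i]\times\mathbb R^2\times\mathbb R$. Put
$$
\mathfrak h(z)=\tfrac\pi2\max(|\operatorname{Re}z|,|\operatorname{Im}z|),\qquad\gamma=\tfrac1{20}|\xi|+\kappa|\eta|,
$$
$$
H=\mathfrak h(\lambda-\gamma)+|\xi|+\tfrac\vartheta4|\eta|,\qquad\omega=1+|\lambda|+|\xi|+\kappa|\eta| .
$$
Assume from now on that $\kappa\le\min(\kappa_0,\vartheta/8)$. We have
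$$
H=\max_{|\operatorname{Re}t|+|\operatorname{Im}t|\le\pi/2}\Big[\operatorname{Re}(\lambda t)+\big(1-\tfrac1{20}\operatorname{Re}t\big)|\xi|+\big(\tfrac\vartheta4-\kappa\operatorname{Re}t\big)|\eta|\Big].
$$
The coefficients of $|\xi|$ and $|\eta|$ are nonnegative. They are radii of analyticity that decrease in time. So $H$ is subadditive, and it is $\vartheta/2$-Lipschitz in $\eta$. For real $|t|\le1$,
$$
H-t\operatorname{Re}\lambda\ge\tfrac{\pi/2-1}{\sqrt2}|\lambda-\gamma|+\tfrac{19}{20}|\xi|+\kappa|\eta|\ge c(\omega-1).\tag{4.5}
$$

A *symbol* $\mathbf a$ is a strongly measurable function of the label, with values in some $\mathcal O(\mathsf B)$. Its *value*, denoted by the same letter in ordinary type, is
$$a(t,x',\cdot)=\sum_\lambda\iint e^{\lambda t+i\xi\cdot x'}\mathbf a(\lambda,\xi,\eta)\,d\xi\,d\eta,\qquad|t|\le1 .$$
Different symbols can have the same value.

For a nonnegative function $\mathsf n$ of the label, put
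$$I(\mathsf n)=\Big\|\sum_\lambda\int e^H\mathsf n\,d\eta\Big\|_{L^1_\xi\cap L^2_\xi}.$$
For $0\le s\le3$ define
$$|\mathbf a|_{\infty,s}=I\big(\omega^s\|\mathbf a\|_{L^\infty,\eta}\big),\qquad|\mathbf a|_{2,s}=\varepsilon^{-1/4}I\big(\omega^s\|\mathbf a\|_{L^2,\eta}\big).$$
By (4.5), $I(\|\mathbf a\|_{\mathsf B,\eta})$ controls $a(t)$ and each of its $(t,x')$-derivatives in $L^\infty_{x'}\mathsf B$. When $\mathsf B$ is a Hilbert space it also controls them in $L^2_{x'}\mathsf B$. If $\mathbf a$ is supported in $\{\varepsilon\omega>\kappa\}$, these bounds gain a factor $e^{-c\kappa/\varepsilon}$.

Symbols are multiplied by convolution in the label, and their values then multiply pointwise. Subadditivity of $H$ and Young's inequality give, for $j\in\{2,\infty\}$,
$$
|\mathbf{ab}|_{j,s}\le|\mathbf a|_{\infty,s}|\mathbf b|_{j,s},\qquad|\mathbf{ab}|_{2,s}\lesssim|\mathbf a|_{2,s}|\mathbf b|_{\infty,0}+|\mathbf a|_{\infty,0}|\mathbf b|_{2,s}.\tag{4.6}
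$$
The first uses that $\omega$ is submultiplicative, the second that it is subadditive. The bounds (2.1) pass to symbols in the same way.

Define the re-expansion
$$(\mathcal E\mathbf a)(\lambda,\xi,\eta')=\int\Delta_{\eta'}\mathbf a(\lambda,\xi,\eta)\,d\eta .$$
It has the same value as $\mathbf a$. Changing $\eta$ by $d$ changes $e^H\omega^s$ by a factor at most $e^{\vartheta d/2}(1+d)^3$. Hence (4.3) gives
$$|Z\mathcal E\mathbf a|_{j,s}\lesssim\kappa^{-1}|\mathbf a|_{j,s+1}\qquad(0\le s\le2).\tag{4.7}$$

### 4.3. Moving the exponents

Let
$$\mathcal G=\{z\in\mathbb Z[i]\setminus\{0\}:\ 2|\operatorname{Re}z|\ge|\operatorname{Im}z|,\ \operatorname{Re}z\ge-2|\operatorname{Im}z|\}.$$
This set avoids cones around the imaginary axis and the negative real axis, where sound waves and diffusive modes lie.

**Lemma 6.** *For $z\in\mathbb Z[i]\setminus\mathcal G$ and real $|t|\le1$,*
$$
e^{zt}=\sum_{\zeta\in\mathcal G}c_{z\zeta}e^{\zeta t},\qquad\sum_\zeta|c_{z\zeta}|\,e^{\mathfrak h(\zeta)}\Big(1+\frac{|\zeta|}{1+|z|}\Big)^3\lesssim e^{\mathfrak h(z)} .
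$$
*Also $t=\sum_{\zeta\in\mathcal G}d_\zeta e^{\zeta t}$, with $C_0:=\sum|d_\zeta|e^{\mathfrak h(\zeta)}(1+|\zeta|)^3<\infty$.*

*Proof.* Let $\varrho=\max(4,\lceil2|z|\rceil)$ and
$$\Phi(\zeta)=\cos\frac{\pi(1+i)\zeta}4\,\cos\frac{\pi(1-i)\zeta}4\,\prod_{j=1}^4\Big(1-\frac\zeta{j\varrho}\Big).$$
The zeros of $\Phi$ are $(2n+1)(1\pm i)$ for $n\in\mathbb Z$, and $\varrho,\dots,4\varrho$. They are simple and belong to $\mathcal G$.

The product of the two cosines is $O(e^{\mathfrak h(\zeta)})$ everywhere. Its modulus is $\gtrsim e^{\mathfrak h(\zeta)}$ on the real axis and on the circles $|\zeta|=2\sqrt2\,n$. At each of its zeros, its derivative has modulus $\simeq e^{\mathfrak h(\zeta)}$. Thus $|\Phi(z)|\lesssim e^{\mathfrak h(z)}$, and at every zero of $\Phi$,
$$|\Phi'(\zeta)|\gtrsim e^{\mathfrak h(\zeta)}\times\begin{cases}(1+|\zeta|/\varrho)^4,&\zeta\notin\mathbb R,\\ \varrho^{-1},&\zeta\in\mathbb R.\end{cases}$$
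Also $|z-\zeta|\gtrsim\varrho+|\zeta|$ at every zero. For the nonreal zeros this holds because $z$ is zero or makes an angle bounded below with the diagonals. For the real zeros it holds because $\varrho\ge2|z|$.

Integrate $e^{\zeta t}/((\zeta-z)\Phi(\zeta))$ over the circles and let $n\to\infty$. The residue theorem gives the expansion, with
$$c_{z\zeta}=\frac{\Phi(z)}{(z-\zeta)\Phi'(\zeta)}.$$
In the weighted sum, the four real zeros contribute $O(e^{\mathfrak h(z)})$. The others contribute at most $Ce^{\mathfrak h(z)}\sum_\zeta\varrho^{-1}(1+|\zeta|/\varrho)^{-2}\lesssim e^{\mathfrak h(z)}$.

The same proof works for all complex $|z|\le1$, with $\varrho=4$. Differentiating at $z=0$ by Cauchy's formula gives the expansion of $t$. ∎

## 5. A right inverse for the linear problem

Let $\mathcal Y$ be the space of symbols $(\mathbf S,\mathbf b)$ with $\Pi\mathbf b=0$, normed by $I(\omega^{3/2}\|(\mathbf S,\mathbf b)\|_{Y_\omega,\eta})$.

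Let $\mathcal X$ be the space of symbols $\mathbf r$ that are supported in $\{\varepsilon\omega\le\kappa\}$ and satisfy $\Lambda_3\mathbf r|_{y=0}=0$, normed by $I(\omega^{3/2}\|\mathbf r\|_{X_\omega,\eta})$. Both spaces are complete.

**Proposition 7.** *For a suitable fixed $\kappa>0$ there are linear maps $\mathcal R:\mathcal Y\to\mathcal X$ and $\mathcal T:\mathcal Y\to\mathcal Y$, bounded uniformly in $\varepsilon$ and $\alpha$, with the following property. If $\mathbf r=\mathcal R(\mathbf S,\mathbf b)$ and $(\mathbf S',\mathbf b')=\mathcal T(\mathbf S,\mathbf b)$, then $(\mathbf S',\mathbf b')$ is supported in $\{\varepsilon\omega>\kappa\}$, and*
$$(\mathcal D+\varepsilon^{-1}L)r=S-S',\qquad Br=\sqrt\alpha\,(b-b')\qquad(|t|\le1).$$

*Proof.* *Step 1: rewriting the source.* Write $\lambda=\lfloor\gamma\rfloor+z$. Then
$$\omega\simeq1+|z|+\gamma,\qquad H=\mathfrak h(z)+|\xi|+\tfrac\vartheta4|\eta|+O(1).$$
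At every label with $z\notin\mathcal G$, expand $e^{zt}$ by Lemma 6. The powers of $\omega$ in the norm of $\mathcal Y$ lie between $1/2$ and $3/2$. So this operation is bounded on $\mathcal Y$, and it preserves values. All labels now have $z\in\mathcal G$. Let $\mathcal T_0(\mathbf S,\mathbf b)$ be the part with $\varepsilon\omega>\kappa$.

*Step 2: solving at each remaining label.* For $z\in\mathcal G$ we have $\operatorname{Re}\lambda\ge-2|\operatorname{Im}\lambda|$ and $|\lambda|\ge(|z|+\lfloor\gamma\rfloor)/5$. Hence $\omega\le200|\lambda|$.

Call a label *resonant* if $4|\operatorname{Re}\lambda|<|\operatorname{Im}\lambda|$ and $|\xi|<2|\lambda|$. Take $\lambda'=\bar\lambda$ at resonant labels and $\lambda'=\lambda$ elsewhere. In both cases (3.1) holds. Lemma 4 gives a solution $h$ at each label, and the solution operator is piecewise continuous in the label. We obtain a bounded map $\mathcal R_0:\mathcal Y\to\mathcal X$.

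At a resonant label the extra term $\mathbf c=(\bar\lambda-\lambda)q\chi_0$, with $q=\langle h,\chi_0\rangle$, is an error. Put $\mathbf c=0$ at the other labels, and define $\mathcal C(\mathbf S,\mathbf b)=(\mathcal E\mathbf c,0)$. The value of $\mathcal R_0(\mathbf S,\mathbf b)$ solves the linear problem whose data are the value of $(1-\mathcal T_0-\mathcal C)(\mathbf S,\mathbf b)$.

*Step 3: the error is small.* At a resonant label,
$$\lfloor\gamma\rfloor=|\operatorname{Re}\lambda-\operatorname{Re}z|>\tfrac14|\operatorname{Im}\lambda| .$$
Therefore $|\lambda|\le5\gamma\le|\lambda|/2+5\kappa|\eta|$, and so $\omega\lesssim\kappa|\eta|$.

Split $q=q_1+q_2$, where $q_1=c_s^{-1}\langle v_3h,\chi_3\rangle$ and $q_2=-c_s^{-1}\Sigma_{33}$. The definition of $X_\omega$, applied to each $U_{is}h$, gives
$$
\varepsilon^{-1/4}\omega^{1/2}\|q_2\|_{L^2,\eta}\lesssim\kappa^{1/2}\|h\|_{X_\omega,\eta},\qquad\varepsilon^{-1/4}\omega^{1/2}\big(\|q_1\|_{L^2,\eta}+\|Zq_1\|_{L^2,\eta}\big)\lesssim\omega\|h\|_{X_\omega,\eta}.
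$$
Apply (4.3) to $q_2$ and (4.4) to $q_1$. For the supremum part of $Y_\omega$, apply (4.3) to $q$ and use $\kappa\omega^{-1}\|\mathbf c\|_{L^\infty,\eta}\lesssim\kappa\|h\|_{X_\omega,\eta}$. Since $\omega/|\eta|\lesssim\kappa$, we get
$$\|\Delta_{\eta'}\mathbf c\|_{Y_\omega,\eta'}\lesssim\kappa^{1/2}(1+d)e^{-\vartheta d}\|h\|_{X_\omega,\eta},\qquad d=|\eta-\eta'| .$$
Integrating in $\eta'$ as in (4.7) shows that $\|\mathcal C\|\le C\kappa^{1/2}$, with $C$ independent of $\kappa$.

Fix $\kappa$ so that $\|\mathcal C\|\le1/2$. Then $\mathcal R=\mathcal R_0(1-\mathcal C)^{-1}$ and $\mathcal T=\mathcal T_0(1-\mathcal C)^{-1}$ have the required properties. ∎

From now on $\kappa$ is fixed, and constants may depend on it.

## 6. The nonlinear construction

Dilating $(t,x)$ by a fixed factor $R_0$ replaces $\varepsilon$ by $R_0\varepsilon$ and leaves $\alpha$ unchanged. It only changes the constants in Theorem 1. We take $R_0=\max(100,4C_0)$ and $\varepsilon_0=1/R_0$. After this dilation $\varepsilon\le1$, and
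$$\|\partial_{t,x}^\beta W^E(t)\|\le C\delta R_0^{-|\beta|}|\beta|!\qquad(|t|\le1).$$

### 6.1. A symbol for the Euler flow

Write $W^E=\sum_jt^jW_j(x)$. Then $\|\partial_x^\beta W_j\|\lesssim\delta(2/R_0)^{j+|\beta|}|\beta|!$. Expanding the exponential in a power series, we find
$$\sum_n\frac1{n!}\big\|e^{3|D_{x'}|}\partial_y^nW_j\big\|_{H^2(\Omega)}\lesssim\delta(2/R_0)^j .$$
Write $W_j=\int e^{i\xi\cdot x'}\hat W_j\,d\xi$. By Taylor's formula, $U_z\hat W_j=\sum_n(\Psi_z-y)^n\partial_y^n\hat W_j/n!$. Using (4.1) and (4.2), with $\mathsf B=H^1\cap W^{1,\infty}(0,\infty)$, we get
$$\big\|e^{2|\xi|}\|\hat W_j(\xi)\|_{\mathsf B,0}\big\|_{L^1_\xi\cap L^2_\xi}\lesssim\delta(2/R_0)^j .$$

Let $d^{*j}$ be the $j$-th convolution power of the sequence $(d_\zeta)$ from Lemma 6. The symbol
$$\mathbf W^E(\lambda,\xi,\eta)=\sum_j d^{*j}_\lambda\,\Delta_\eta\hat W_j(\xi)$$
has value $W^E$, and its $u_3$-component vanishes at $y=0$. We have $e^H\omega^3\lesssim e^{\mathfrak h(\lambda)}(1+|\lambda|)^3e^{2|\xi|+3\vartheta|\eta|/4}$. So (4.3) gives
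$$
|(\mathbf W^E,\partial_y\mathbf W^E)|_{\infty,3}+\varepsilon^{1/4}|(\mathbf W^E,\partial_y\mathbf W^E)|_{2,3}\lesssim\delta\sum_j(2C_0/R_0)^j\lesssim\delta .\tag{6.1}
$$

Define the corrector
$$\mathbf w^c=-e^{-y/\sqrt\varepsilon}\,(0,\mathbf u_1^E,\mathbf u_2^E,0,\boldsymbol\theta^E).$$
Then $(\mathbf W^E+\mathbf w^c)_*=0$ on the wall. By (4.2), $\operatorname{Re}\Psi_z\ge y/2$, and therefore
$$|\mathbf w^c|_{j,3}+\varepsilon^{1/2}|\partial_y\mathbf w^c|_{j,3}\lesssim\delta\qquad(j=2,\infty).\tag{6.2}$$

### 6.2. Reformulation

Given $r$ with $\Lambda_3r|_{y=0}=0$, set
$$w=w^c+\Lambda r,\qquad W=W^E+w,\qquad g=r-(\Lambda r)\cdot e,\qquad f^a=m(W)+g .$$
Note that $g=r^\perp-(\Lambda r^\perp)\cdot e$ and $f^a=r+(W^E+w^c)\cdot e+n(W)$.

Maxwellians annihilate $Q$, so $Lm(W)=\Gamma(m(W),m(W))$. On the wall, $(W^E+w^c)\cdot e$ is a multiple of $\sqrt\mu$, and $n(W)$ is even in $v_3$. Hence
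$$
\mathcal Df^a+\varepsilon^{-1}\big(Lf^a-\Gamma(f^a,f^a)\big)=(\mathcal D+\varepsilon^{-1}L)r-S,\qquad Bf^a=Br-\sqrt\alpha\,b,\tag{6.3}
$$
where
$$
S=-\mathcal D\big[(W^E+w^c)\cdot e\big]-n'(W)\mathcal DW+\varepsilon^{-1}\Gamma(2m(W)+g,g),\tag{6.4}
$$
$$b=-\sqrt\alpha\,(I-\Pi)\,n(W)|_{y=0}.\tag{6.5}$$

The hydrodynamic part of $S$ has additional structure. When $u_3=0$, the normal flux $\int v_3(1,v,|v|^2)\mathcal M_W\,dv$ equals $(0,0,0,1+p,0)$, which is affine in $W$. This has two consequences:
$$P(v_3\,w^c\cdot e)=0,\qquad P(v_3n(W))=u_3\,G(W),$$
where $G$ is holomorphic near $0$, takes values in $\ker L$, and satisfies $G(0)=0$.

The Euler equations say that $P\mathcal Dm(W^E)=0$. Put $\tilde n=n(W)-n(W^E)$, $\tilde G=G(W)-G(W^E)$ and $w_3=\Lambda_3r$. Then
$$
PS=-P(\partial_t+v'\cdot\nabla_{x'})(w^c\cdot e+\tilde n)-\partial_y\big[u_3^E\tilde G+w_3G(W^E)+w_3\tilde G\big].\tag{6.6}
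$$

### 6.3. The fixed point

For $\mathbf r\in\mathcal X$ we define a symbol $\mathcal N(\mathbf r)=(\mathbf S,\mathbf b)$ whose value is $(S,b)$. We use (6.4) for $\mathbf S^\perp$, (6.5) for $\mathbf b$, and (6.6) for $P\mathbf S$. Holomorphic functions of symbols are defined by their power series, and $\nabla_{t,x}$ acts as $\nabla=(\lambda,i\xi,\partial_y)$. Each term $\partial_y(uG)$ in (6.6) is represented by
$$\mathfrak d(\mathbf u,\mathbf G)=(\partial_y\mathbf u)\,\mathbf G+(\mathbf u/\varphi)\,Z\mathcal E\mathbf G .$$

Put $[\mathbf u]_{j,s}=|\partial_y\mathbf u|_{j,s}+|\mathbf u/\varphi|_{j,s}$. If $\mathbf u$ vanishes on the wall, Hardy's inequality and (4.1) give $[\mathbf u]_{j,s}\lesssim|(\mathbf u,\partial_y\mathbf u)|_{j,s}$.

Let $\delta\le\rho\ll1$ and $\|\mathbf r\|_{\mathcal X}\le2\rho$. We use (6.1), (6.2), the definition of $X_\omega$, and the fact that $\varepsilon\omega\le1$ on the support of $\mathbf r$. They show that each of the following quantities is $O(\rho)$:
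$$
\begin{aligned}
&|(\mathbf w,\mathbf g)|_{2,2}+|(\mathbf w,\mathbf g)|_{\infty,3/2},&&\varepsilon^{-1/2}|\nu^{1/2}\mathbf g|_{2,3/2},\\
&\varepsilon^{1/2}|\nabla\mathbf W|_{2,3/2}+\varepsilon|\nabla\mathbf W|_{\infty,3/2},\qquad&&[\mathbf w_3]_{2,1}+[\mathbf w_3]_{\infty,1/2}+[\mathbf u_3^E]_{\infty,1},\\
&\varepsilon^{-1/4}\alpha^{1/2}\big|\mathbf W_*|_{y=0}\big|_{\infty,3/2}.
\end{aligned}\tag{6.7}
$$

The maps $m$ and $n$ are holomorphic near $0$, with values in the space of functions that are $O(e^{-|v|^2/8})$. Let $\mathsf G$ be any of $m,n,n',G$, and let $j\ge1$ be its order of vanishing at $0$. By (4.6),
$$
|\mathsf G(\mathbf W)|_{\infty,3/2}+|\mathsf G(\mathbf W^E)|_{\infty,2}+|\mathsf G(\mathbf W)-\mathsf G(\mathbf W^E)|_{2,2}\lesssim\rho^j .\tag{6.8}
$$
For the last term, note that every monomial of the difference contains a factor $\mathbf w^\beta$ with $\beta\ne0$. The second inequality in (4.6) gives $|\mathbf w^\beta|_{2,2}\le(C\rho)^{|\beta|}$.

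The norm of $\mathcal Y$ is equivalent to
$$
|P\mathbf S|_{2,1}+|P\mathbf S|_{\infty,1/2}+\varepsilon^{1/2}|\nu^{-1/2}\mathbf S^\perp|_{2,3/2}+\varepsilon|\nu^{-1}\mathbf S^\perp|_{\infty,3/2}+\varepsilon^{-1/4}|\mathbf b|_{\infty,3/2}.
$$
We estimate the terms of $\mathcal N(\mathbf r)$ in this norm.

1. The first term of (6.4) and the term with $w^c\cdot e$ in (6.6) do not depend on $\mathbf r$. They are $O(\delta)$ by (6.1) and (6.2).

2. The other two terms of $\mathbf S^\perp$ are $O(\rho^2)$ by (2.1), (4.6), (6.7) and (6.8).

3. The term with $\tilde n$ in (6.6) is bounded by $C(|\tilde{\mathbf n}|_{2,2}+|\tilde{\mathbf n}|_{\infty,3/2})\lesssim\rho^2$.

4. For the normal fluxes, (4.6) and (4.7) give
$$
\begin{aligned}
|\mathfrak d(\mathbf u_3^E,\tilde{\mathbf G})|_{2,1}&\lesssim[\mathbf u_3^E]_{\infty,1}|\tilde{\mathbf G}|_{2,2},\\
|\mathfrak d(\mathbf w_3,G(\mathbf W^E))|_{2,1}&\lesssim[\mathbf w_3]_{2,1}|G(\mathbf W^E)|_{\infty,2},\\
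|\mathfrak d(\mathbf w_3,\tilde{\mathbf G})|_{2,1}&\lesssim[\mathbf w_3]_{2,1}|\tilde{\mathbf G}|_{\infty,1}+[\mathbf w_3]_{\infty,0}|\tilde{\mathbf G}|_{2,2}.
\end{aligned}
$$
In all three cases, $|\mathfrak d(\mathbf u,\mathbf G)|_{\infty,1/2}\lesssim[\mathbf u]_{\infty,1/2}|\mathbf G|_{\infty,3/2}$. Each of these bounds is $O(\rho^2)$.

5. We have $n(p,0,0)=0$. So each monomial of $n$ has degree at least two and contains a component of $W_*$. The last bound in (6.7) gives $\varepsilon^{-1/4}|\mathbf b|_{\infty,3/2}\lesssim\rho^2$.

Thus $\mathcal N$ is the sum of a constant of norm $O(\delta)$ and a holomorphic map bounded by $C\rho^2$ on the ball of radius $2\rho$. By Cauchy's inequality, its Lipschitz constant on the ball of radius $\rho$ is $O(\rho)$.

The involution $\mathbf r^\dagger(\lambda,\xi,\eta)=\overline{\mathbf r(\bar\lambda,-\xi,-\eta)}$ is an isometry of $\mathcal X$ and conjugates values. Take $\rho=C_1\delta$ with $C_1$ large, and then take $\delta_0$ small. The map
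$$\mathbf r\longmapsto\tfrac12\big(\mathcal R\mathcal N(\mathbf r)+(\mathcal R\mathcal N(\mathbf r))^\dagger\big)$$
is a contraction of the ball of radius $\rho$. At its fixed point $r$ is real, and hence so are $S$, $b$ and $f^a$.

Take real parts in Proposition 7, and use (6.3) and (4.5). For $|t|\le1$,
$$\mathcal Df^a+\varepsilon^{-1}Lf^a=\varepsilon^{-1}\Gamma(f^a,f^a)+\mathfrak e,$$
where, at each such time,
$$
\|\nu^{-1/2}\mathfrak e\|+\|\nu^{-1}\mathfrak e\|_\infty+\|v_3^{1/2}Bf^a\|+\|Bf^a\|_\infty\lesssim\delta\varepsilon^{-1}e^{-c\kappa/\varepsilon}\lesssim\delta e^{-c_1/\varepsilon}.\tag{6.9}
$$
We choose $0<c_1\le\frac14\inf\nu$. By (6.1), (6.7) and (6.8),
$$\|f^a\|_\infty+\|f^a\|_\nu\lesssim\delta .\tag{6.10}$$

The difference $d^a=f^a-m(W^E)$ has a symbol with $|\mathbf d^a|_{2,2}\lesssim\delta$. By (4.7),
$$\|d^a\|+\sup_{x'}\big(\|d^a\|_{L^2_{y,v}}+\|Zd^a\|_{L^2_{y,v}}\big)\lesssim\delta\varepsilon^{1/4}.\tag{6.11}$$

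## 7. Proof of Theorem 1

For real $\sigma(v)\ge\nu/(4\varepsilon)$ and a given time interval, put
$$\|h\|_\sigma=\sup_t(\|h\|+\|h\|_\infty)+\|\sigma^{1/2}h\|_{L^2_{t,x,v}},\qquad\|S\|_\sigma'=\|S/\sigma\|_\infty+\|\sigma^{-1/2}S\|_{L^2_{t,x,v}} .$$
By (2.1), both $\Gamma$ and $\Gamma^+$ satisfy
$$\|\varepsilon^{-1}\Gamma(f,h)\|'_\sigma\lesssim\|f\|_\infty\|h\|_\sigma .\tag{7.1}$$

**Step 1: a nonnegative datum.** Let $\mathsf F=\sqrt\mu+f^a$ and $\phi=\max(-\mathsf F,0)$. Then $\phi\le|f^a|$. Where $\phi>0$ we have $\sqrt\mu\le C\delta$, and so $|v|\ge V$, where $V\to\infty$ as $\delta_0\to0$.

The collision frequency of $\sqrt\mu\,\mathsf F$ is at least $\nu/2$. Also $\Gamma^+(\mathsf F,\mathsf F)\ge-2\Gamma^+(\sqrt\mu+|f^a|,\phi)$. The chain rule along characteristics and the positivity of the reflection operator therefore give
$$
\mathcal D\phi+\frac\nu{2\varepsilon}\phi\le\frac1\varepsilon1_{|v|\ge V}K_+\phi+\frac2\varepsilon\Gamma^+(|f^a|,\phi)+|\mathfrak e|,\qquad B\phi\le|Bf^a| .
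$$

Apply (2.2) and the comparison principle to $\tilde\phi=e^{c_1t/\varepsilon}\phi$ on $[-1,0]$, with $\sigma=\nu/(4\varepsilon)$. By (6.9), (6.10) and (7.1),
$$\|\tilde\phi\|_\sigma\le C\delta e^{-c_1/\varepsilon}+C(V^{-1/2}+\delta)\|\tilde\phi\|_\sigma .$$
The left side is finite by (6.10). For small $\delta_0$ it follows that $\|\phi(0)\|+\|\phi(0)\|_\infty\lesssim\delta e^{-c_1/\varepsilon}$.

Define $f^{\rm in}=f^a(0)+\phi(0)$. Then $\sqrt\mu+f^{\rm in}\ge0$.

**Step 2: the exact solution.** Suppose that $\|f_0-f^{\rm in}\|+\|f_0-f^{\rm in}\|_\infty\lesssim\delta e^{-c_1/\varepsilon}$. Write $f=f^a+e^{Mt/\varepsilon}h$ and $\sigma=(\nu+M)/\varepsilon$, where $M$ is a large constant. We must solve
$$
\mathcal Dh+\sigma h=\varepsilon^{-1}\big[Kh+\Gamma(2f^a+e^{Mt/\varepsilon}h,h)\big]-e^{-Mt/\varepsilon}\mathfrak e,\qquad Bh=-e^{-Mt/\varepsilon}Bf^a,
$$
with $h(0)=f_0-f^a(0)$.

We have $\|\varepsilon^{-1}Kh\|_\sigma'\lesssim M^{-1}\|h\|_\sigma$. Fix $M$ large and put $T=\min(1,c_1/(2M))$. By (2.2) and (7.1), for small $\delta_0$ the problem is a contraction on a ball $\|h\|_\sigma\le C\delta e^{-c_1/\varepsilon}$ over $[0,T]$. Its solution satisfies
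$$\sup_{0\le t\le T}\big(\|f-f^a\|+\|f-f^a\|_\infty\big)\lesssim\delta e^{-c_1/(2\varepsilon)} .\tag{7.2}$$

The supremum part of the same estimate, applied to the difference of two solutions, gives uniqueness in the class $\|f\|_\infty\le C\delta_0$.

If $\sqrt\mu+f_0\ge0$, repeat Step 1 for $f$ on $[0,T]$. The datum and the errors now vanish, so $\phi=0$ and $F\ge0$.

**Step 3: the estimates.** Part (a) follows from (6.10), (6.11) and (7.2).

For (b), note that
$$\big|\partial_y\big(\varphi\|d^a\|_{L^2_v}^2\big)\big|\le\|d^a\|^2_{L^2_v}+2\|d^a\|_{L^2_v}\|Zd^a\|_{L^2_v}.$$
Integrate from $y$ to $\infty$. Then use (6.11), (7.2) and $\varphi\simeq\min(y,1)$.

For (c), let $a>0$ be the $L^2(\mathbb R^2)$ norm of the wall trace of $W_*^E(t)$. By (6.7), the trace of $W_*=W_*^E+w_*$ has norm $O(\delta\varepsilon^{1/4}\alpha^{-1/2})=o(1)$. By (6.1) and (6.7), $\|\partial_yw\|\lesssim\delta\varepsilon^{-1/4}$. For small $\varepsilon$, the trace inequality gives
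$$a^2/4\le\big\|w_*|_{y=0}\big\|^2\le2\|w\|\,\|\partial_yw\|\lesssim\delta\varepsilon^{-1/4}\|w\| .$$
Since $\Lambda g=0$, we have $\Lambda d^a=w+O(\delta|w|)$. Hence $\|d^a\|\gtrsim\|w\|\gtrsim a^2\delta^{-1}\varepsilon^{1/4}$. Together with (7.2), this proves (c). Undoing the dilation completes the proof. ∎

## 8. Analytic Euler flows and the proof of Theorem 2

We use the holomorphic form of the abstract Cauchy–Kovalevskaya theorem [Ni, N2]. Let $(\mathsf B_\rho)_{0<\rho\le1}$ be a scale of Banach spaces. Suppose that $\mathcal F(0)=0$ and that, for $\rho'<\rho$, $\mathcal F$ maps the ball $\{\|w\|_\rho<2\}$ holomorphically into $\mathsf B_{\rho'}$, with Lipschitz constant $C/(\rho-\rho')$. If $\|w_0\|_1\le1$, then the problem $w'=\mathcal F(w)$, $w(0)=w_0$, has a unique holomorphic solution with $\|w(t)\|_\rho<2$ for $|t|<c(1-\rho)$. The constant $c$ depends only on $C$.

**Lemma 8.** *There are $\rho_0,a_0,C>0$ with the following property. Let $W_0$ be real and reflection-symmetric on $\mathbb R^3$, with $a=\|e^{\rho_0|D|}W_0\|\le a_0$. Then (1.2) has a solution with datum $W_0$ that satisfies (1.3) with $\delta=Ca$.*

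*Proof.* Use the Banach algebras with norms $\|e^{\rho|D|}W\|_{H^2(\mathbb R^3)}$. Suppose first that the datum has small norm $a'$ at $\rho=1$. The equation for $W/a'$ satisfies the hypotheses above, with an absolute constant. Cauchy's estimates give
$$\|\partial_{t,x}^\beta W\|\lesssim a'C^{|\beta|}|\beta|!\qquad(|t|\le c/4).$$
By uniqueness the solution is real and reflection-symmetric, so $u_3=0$ on the wall.

Now dilate $(t,x)$ by $R_1=\max(C,4/c)$, and take $\rho_0=2R_1$. ∎

*Proof of Theorem 2.* Let $M=\max(1,\tau/T)$, and suppose first that $e^{\rho_0M|D|}V_0\in L^2$. For small $\varepsilon$, Lemma 8 applies to the datum $\delta_\varepsilon V_0(M\cdot)$. Apply Theorem 1 to the resulting flow, with Knudsen number $\varepsilon/M$, and dilate back.

We obtain an Euler solution $W^E$ with datum $\delta_\varepsilon V_0$, and a solution $F_\varepsilon=\mu+\delta_\varepsilon\sqrt\mu f_\varepsilon\ge0$ on $[0,\tau]$. They satisfy
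$$\|\delta_\varepsilon f_\varepsilon-m(W^E)\|\le C\delta_\varepsilon\varepsilon^{1/4},\qquad\|f_\varepsilon\|_\infty\le C,\qquad\|W^E\|_{H^3}\le C\delta_\varepsilon,$$
where $C$ depends only on $V_0$, $\tau$ and $l$.

The difference $W^E-\delta_\varepsilon V$ solves the acoustic system with zero datum and a source of $L^2$ norm $O(\delta_\varepsilon^2)$. The acoustic group preserves the norm $\|V\cdot e\|$. Therefore $\|W^E-\delta_\varepsilon V\|=O(\delta_\varepsilon^2)$. Since also $\|n(W^E)\|=O(\delta_\varepsilon^2)$, we get
$$\sup_{0\le t\le\tau}\|f_\varepsilon-V\cdot e\|\le C(\varepsilon^{1/4}+\delta_\varepsilon).$$

For general $V_0\in L^2$, apply this result to $V_0^{(j)}=1_{|D|\le j}V_0$, which is real and reflection-symmetric. We obtain constants $C_j$ and thresholds $\varepsilon_j>0$. Choose $j=j(\varepsilon)\to\infty$ so slowly that $\varepsilon\le\varepsilon_j$ and $C_j(\varepsilon^{1/4}+\delta_\varepsilon)\to0$. The error is then at most
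$$C_j(\varepsilon^{1/4}+\delta_\varepsilon)+C\|V_0^{(j)}-V_0\|,$$
which tends to zero. ∎
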